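\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\al{\alpha}
\def\la{\lambda}
\def\om{\omega}
\def\eps{\varepsilon}
\def\phi{\varphi}

\begin{document}
\title{Lehmer's problem for Salem numbers of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the logarithmic Mahler measure of an integer polynomial, if positive, has a positive lower bound depending only on the height of the polynomial (the largest modulus of a coefficient) and on the number of its roots outside the unit circle. The bound does not involve the degree, the length or the number of monomials. In particular, Salem numbers of bounded height do not accumulate at $1$. We also show that their closure has dimension zero.

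These results remain true when the $n$th coefficient is allowed to be as large as $A\exp(n^\beta)$, for any fixed $A$ and any $\beta<1/3$. For every $\beta>1/3$, on the other hand, the lower bound for Salem numbers is equivalent to the unrestricted conjecture that Salem numbers do not accumulate at $1$.
\end{abstract}

\maketitle

\section{Introduction}\label{S-intro}

Let
\begin{equation}\label{E-f}
f(z)=a_0z^d+a_1z^{d-1}+\dots+a_d=a_0\prod_{i=1}^d(z-\al_i),\qquad a_0\ne0,
\end{equation}
have integer coefficients. Its Mahler measure is $M(f)=|a_0|\prod_i\max(1,|\al_i|)$, and we put $m(f)=\log M(f)$. Its {\it length} is $\sum_n|a_n|$, and its {\it height} is $\max_n|a_n|$. Lehmer \cite{Le} asked whether $m(f)$ can be positive but arbitrarily small. Boyd \cite{BoSpec} conjectured that the Mahler measures of integer polynomials in any number of variables form a closed set, which would imply that it cannot.

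The question is open even when $f$ has a single root outside the unit circle. By Smyth's theorem \cite{Sm71} on nonreciprocal polynomials, this case comes down to {\it Salem numbers}: real algebraic integers $\tau>1$ whose other conjugates lie in the closed unit disc, at least one of them on its boundary. Salem \cite{Sa} asked for the closure of the set of these numbers, and it is still not known whether this closure contains $1$; see \cite{Bo77,Ng}. For a Salem number of degree $d$, as for a general algebraic number, the best lower bound for $m(f)$ remains Dobrowolski's \cite{Do79}, of order $(\log\log d/\log d)^3$.

Bounds independent of $d$ are known for sparse polynomials. Mignotte \cite{Mi} gave one in terms of the length, and Dobrowolski, Lawton and Schinzel \cite{DLS} gave one in terms of the number of monomials; see also \cite{Do06}. Smyth \cite{Sm} proved that the measures of the integer polynomials of length at most $B$ form a closed set in which $0$ is isolated. For related work on sparse polynomials see \cite{DS,MS}. Among polynomials with many terms, Borwein, Dobrowolski and Mossinghoff \cite{BDM} settled the case of odd coefficients and no cyclotomic factor, by means of a congruence.

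In this paper we replace the bound on the length by a bound on the height. No sparsity or congruence is assumed.

\begin{theorem}\label{T-1}
There is an absolute constant $C$ with the following property. Let $A,\nu\ge1$, and let $f\in\Z[z]$ have height at most $A$ and at most $\nu$ roots of modulus greater than $1$, counted with multiplicity. Then either $m(f)=0$ or
\[
m(f)\ge\exp\big(-C\log^6(3A\nu)\big).
\]
\end{theorem}

The polynomial $f$ need not be irreducible, and it may have any number of cyclotomic factors. Call the product of the minimal polynomial of a Salem number $\tau$ with any cyclotomic polynomials a {\it Salem polynomial} for $\tau$. The case $\nu=1$ gives the following.

\begin{cor}\label{C-1}
A Salem number that has a Salem polynomial of height at most $A$ is at least $1+\exp(-C\log^6 3A)$, whatever its degree.
\end{cor}

As far as we know, this is new even for coefficients in $\{-1,0,1\}$, the class containing the minimal polynomial of Lehmer's number $1.17628\ldots$. The method also allows the coefficients to grow quickly as one moves away from the leading one.

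\begin{theorem}\label{T-2}
For each $\beta$ with $0<\beta<1/3$ there is a constant $C(\beta)$ with the following property. Let $A,\nu\ge1$, and suppose that the integer polynomial \eqref{E-f} has at most $\nu$ roots of modulus greater than $1$ and satisfies
\begin{equation}\label{E-growth}
|a_n|\le A\exp(n^\beta)\qquad(0\le n\le d).
\end{equation}
Then either $m(f)=0$ or $m(f)\ge\exp\big(-(2\nu\log3A)^{C(\beta)}\big)$.
\end{theorem}

The exponent $1/3$ is exactly the point at which \eqref{E-growth} ceases to be a restriction.

\begin{theorem}\label{T-3}
There is an absolute constant $C$ such that every monic $f\in\Z[z]$ can be multiplied by cyclotomic polynomials to give a polynomial $z^{d'}+a_1'z^{d'-1}+\dots+a'_{d'}$ with
\[
|a_n'|\le M(f)\exp\big(Cn^{1/3}\sqrt{\log 2n}\,\big)\qquad(1\le n\le d').
\]
\end{theorem}

Let $\mathcal T(A,\beta)$ be the set of Salem numbers having a Salem polynomial that satisfies \eqref{E-growth}. If $\beta>1/3$, Theorem \ref{T-3} shows that $\mathcal T(A,\beta)$ contains every Salem number below $2$ once $A$ is large enough. So for each such $\beta$, the assertion that $\inf\mathcal T(A,\beta)>1$ for all $A$ is equivalent to Lehmer's conjecture for all Salem numbers. Below the threshold we obtain a further piece of information on Salem's question.

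\begin{theorem}\label{T-4}
If $A\ge1$ and $0<\beta<1/3$, then the closure of $\mathcal T(A,\beta)$ is a compact subset of $(1,\infty)$ of upper box dimension zero.
\end{theorem}

These results do not prove the conjecture of Lehmer or that of Boyd, even for Salem numbers. Every algebraic number of Mahler measure less than $2$ is a root of a polynomial of height $1$ \cite{Pa}, but nothing bounds the number of roots of that polynomial outside the unit circle, and our bounds depend on this number. They use it only through the fact that a monic $f$ has a root $\al$ with $\log|\al|\ge m(f)/\nu$; see Proposition \ref{P-main}.

The proof runs as follows. Suppose that $f$ is monic and that $\eps=m(f)$ is very small, and write $z^df(1/z)=\prod_n(1-z^n)^{w_n}$ with $w_n\in\Z$. To an integer $q$ of size about $1/\eps$ we attach the integer power series $\prod_k(1-z^k)^{w_{qk}}$. The large roots of $f$ force these series to differ from one another within their first $N\approx\nu^2\log(1/\eps)$ coefficients. In Section \ref{S-circle} we show that the growth condition makes the contribution of the remaining roots small for most $q$. In Section \ref{S-count} we show that there are then few possibilities for those $N$ coefficients, far fewer than $1/\eps$. This contradiction is worked out in Section \ref{S-main}.

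The integrality of the $w_n$ is equivalent to the classical congruences between power sums, whose use in this subject goes back to Dobrowolski and is central to Dimitrov's proof \cite{Di} of the Schinzel--Zassenhaus conjecture. Lemma \ref{L-spike} is an estimate of the kind introduced by Korenblum \cite{Ko} for functions of restricted growth in the disc. Proposition \ref{P-count} descends from the coefficient method of Dufresnoy and Pisot \cite{DP}, and its proof uses an increasing Hilbert space norm, as in Novikoff's bound for the perceptron \cite{No}.

\section{Preliminaries}\label{S-prelims}

We write $\T=\R/\Z$ and $\hat\sigma(n)=\int_\T\sigma(t)e^{-2\pi int}\,dt$, and $\mu$ denotes the M\"obius function. We need two standard results.

\begin{proposition}[{Tur\'an's second main theorem; see \cite[Chapter 5]{Mo}}]\label{P-Turan}
Let $u_1,\dots,u_n$ and $z_1,\dots,z_n$ be complex numbers with $|z_1|\ge\dots\ge|z_n|$, and let $h\ge0$ be an integer. Then for some integer $k$ with $h+1\le k\le h+n$ we have
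\[
\Big|\sum_{i=1}^nu_iz_i^k\Big|\ge\Big(\frac n{8e(h+n)}\Big)^n|z_1|^k\min_{1\le j\le n}|u_1+\dots+u_j|.
\]
\end{proposition}

\begin{proposition}[{From the fundamental lemma of the sieve; see \cite[Chapter 2]{HR}}]\label{P-sieve}
There is an absolute constant $\eta>0$ such that, if $2\le N\le P^\eta$, then at least $\eta P/\log N$ integers in $(P,2P]$ have no prime factor $\le N$.
\end{proposition}

Now let $f\in\Z[z]$ be monic, and put
\[
F(z)=z^df(1/z)=1+a_1z+\dots+a_dz^d=\prod_i(1-\al_iz).
\]
Like every element of $1+z\Z[[z]]$, it has a formal expansion $F=\prod_{n\ge1}(1-z^n)^{w_n}$ with $w_n\in\Z$, found by removing one coefficient at a time. If $\log F=\sum_{n\ge1}\ell_nz^n$, then
\begin{equation}\label{E-witt}
-n\ell_n=\sum_{j\mid n}jw_j.
\end{equation}
We separate the large roots from the others by writing
\begin{equation}\label{E-split}
F=Be^{\phi},\qquad B(z)=\prod_{|\al|>1}\frac{1-\al z}{1-z/\bar\al},\qquad\phi(z)=\sum_{n\ge1}c_nz^n.
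\end{equation}
Here and below $\al$ runs over roots of $f$, with multiplicity. We have $B(0)=1$, and $|B|\le M(f)$ in the unit disc. The function $e^\phi$ is a real polynomial of degree at most $d$ with no zero in the open disc, so the $c_n$ are real and $|c_n|\le d/n$. Also
\begin{equation}\label{E-b}
\ell_n=b_n+c_n,\qquad b_n=-\frac1n\sum_{|\al|>1}\big(\al^n-\bar\al^{-n}\big),
\end{equation}
and for $|\al|>1$ we have
\begin{equation}\label{E-sinh}
|\al^n-\bar\al^{-n}|=|\al|^n-|\al|^{-n}\le2n|\al|^n\log|\al|.
\end{equation}

Fix $\gamma$ with $0<\gamma<1/2$. A nondecreasing function $\om:[1,\infty)\to[1,\infty)$ will be called a {\it $\gamma$-majorant} for $f$ if, for all $x,t\ge1$,
\[
\om(tx)\le t^\gamma\om(x)\qquad\text{and}\qquad\log|F(z)|\le\om(x)\quad\text{for }|z|\le e^{-1/x}.
\]
Constants implied by $\ll$ depend at most on $\gamma$, unless we say otherwise. They never depend on $d$.

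\begin{lemma}\label{L-majorant}
If $f$ has height at most $A$, then $4+\log(2Ax)$ is a $\frac14$-majorant for $f$. If $f$ satisfies \eqref{E-growth} with $0<\beta<1/3$, then $\log A+C_\beta x^\gamma$ is a $\gamma$-majorant for $f$, where $\gamma=\beta/(1-\beta)<1/2$ and $C_\beta$ depends only on $\beta$.
\end{lemma}

\begin{proof}
Let $x\ge1$ and $|z|\le e^{-1/x}$. In the first case $|F(z)|\le A/(1-e^{-1/x})\le2Ax$, and the scaling condition follows from $1+\frac14\log t\le t^{1/4}$. In the second case we use $n^\beta\le n/(2x)+(2x)^\gamma$, which is seen by comparing $n$ with $(2x)^{1/(1-\beta)}$. It gives $|F(z)|\le4Ax\exp((2x)^\gamma)$.
\end{proof}

\section{The contribution of the roots in the unit disc}\label{S-circle}

Throughout this section $\om$ is a $\gamma$-majorant for the monic polynomial $f$. For $x\ge1$ put
\[
W_x(t)=\om(x)-\log|F(e^{-1/x}e^{2\pi it})|\qquad(t\in\T).
\]
Then $W_x\ge0$, and $\int_\T W_x\le\om(x)$ by Jensen's formula. The next lemma says that the mass of $W_x$ near any $s$ points has a bound that does not depend on $x$.

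Let $P_x$ be the Poisson kernel with $\hat P_x(n)=e^{-|n|/x}$. It is the periodization of the Cauchy density with scale $1/(2\pi x)$, so its mass outside $[-\delta,\delta]$ is at most $1/(\pi^2x\delta)$.

\begin{lemma}\label{L-spike}
Let $Z\subset\T$ have $s\ge1$ points. For $x\ge s$ let $Z_x$ be the set of points of $\T$ within $(sx)^{-1/2}$ of $Z$. Then
\[
I(x):=\int_{Z_x}W_x\ll\om(s).
\]
\end{lemma}

\begin{proof}
If $s\le x<2s$, then $I(x)\le\om(x)\le2\om(s)$. Suppose that $x\ge2s$. As $\log|F|$ is subharmonic, its values on $|z|=e^{-2/x}$ are at most the Poisson integral of its values on $|z|=e^{-1/x}$. Hence
\[
P_x*W_x\le W_{x/2}+\om(x).
\]
We integrate this over $Z_{x/2}$. That set has measure at most $3\sqrt{s/x}$, and it contains the interval of radius $\delta=(\sqrt2-1)(sx)^{-1/2}$ about each point of $Z_x$. Since $1/(\pi^2x\delta)\le\frac14\sqrt{s/x}$, we obtain
\[
\Big(1-\tfrac14\sqrt{s/x}\Big)I(x)\le I(x/2)+3\om(x)\sqrt{s/x}\le I(x/2)+3\om(s)(s/x)^{1/2-\gamma}.
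\]
Now halve $x$ repeatedly until it lies in $[s,2s)$. The result follows because both $\prod_{j\ge1}(1-\frac142^{-j/2})^{-1}$ and $\sum_{j\ge1}2^{-j(1/2-\gamma)}$ converge.
\end{proof}

\begin{proposition}\label{P-decomp}
Let $1\le D\le K$ be integers. There are $\sigma\in L^1(\T)$ and complex numbers $\rho_n$ such that $c_n=\hat\sigma(n)+\rho_n$ for $1\le n\le K$, and
\[
\|\sigma\|_1\ll\om(D)+m(f),\qquad\sum_{n=1}^K|\rho_n|^2\ll\frac{K\om(D)^2}D.
\]
If $D=K$, we may take all $\rho_n=0$.
\end{proposition}

\begin{proof}
Cut $\T$ into $K$ equal arcs, and let $v_1\ge v_2\ge\dots\ge v_K$ be the integrals of $W_K$ over them. Apply Lemma \ref{L-spike} with $x=K$ to the midpoints of the first $s$ of these arcs. As $1/K\le(sK)^{-1/2}$, we get
\[
sv_s\le v_1+\dots+v_s\ll\om(s)\qquad(1\le s\le K).
\]
Write $W_K=W'+W''$, where $W'$ is the restriction of $W_K$ to the first $D$ arcs. Then $\|W'\|_1\ll\om(D)$.

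The Fej\'er kernel $\Phi(t)=\sum_{|n|<2K}(1-\frac{|n|}{2K})e^{2\pi int}$ satisfies $0\le\Phi(t-t')\ll K/(1+h)^2$ when $t$ and $t'$ lie in arcs that are $h$ places apart on the circle. Using $2v_iv_j\le v_i^2+v_j^2$, we deduce that
\[
\sum_{n=1}^K|\widehat{W''}(n)|^2\le2\iint\Phi(t-t')W''(t)W''(t')\,dt\,dt'\ll K\sum_{s>D}v_s^2\ll K\sum_{s>D}\frac{\om(s)^2}{s^2}.
\]
The last sum is $\ll\om(D)^2/D$, because $\om(s)\le(s/D)^\gamma\om(D)$ and $2\gamma<1$.

Put $r=e^{-1/K}$ and $G(t)=m(f)-\log|B(re^{2\pi it})|$. Then $G\ge0$ and $\int_\T G\le m(f)$. By \eqref{E-split}, the function $\operatorname{Re}\phi(re^{2\pi it})$ differs from $G-W_K$ by a constant. Therefore
\[
c_n=2r^{-n}\big(\hat G(n)-\widehat{W'}(n)-\widehat{W''}(n)\big)\qquad(n\ge1).
\]
The function $Q(t)=r^{-K}e^{2\pi iKt}P_K(t)$ has $\|Q\|_1=e$ and $\hat Q(n)=r^{-n}\le e$ for $1\le n\le K$. So we can take $\sigma=2Q*(G-W')$ and $\rho_n=-2r^{-n}\widehat{W''}(n)$.
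\end{proof}

The case $D=1$ and the Cauchy--Schwarz inequality give the following.

\begin{cor}\label{C-mean}
If $m(f)\le1$, then $\sum_{n\le x}|c_n|\ll x\,\om(1)$ for all $x\ge1$.
\end{cor}

\section{Counting integer power series}\label{S-count}

Let $R,T\ge1$, and let $N\ge2$ be an integer. We say that a series $G\in1+z\Z[[z]]$ is {\it of type $(R,T,N)$} if
\begin{equation}\label{E-type}
\log G\equiv L:=\theta\log E+\sum_{k\ge1}\hat\sigma(k)z^k\pmod{z^N}
\end{equation}
for some $\theta\in[0,1]$, some $\sigma\in L^1(\T)$ with $\|\sigma\|_1\le T$, and some function $E$ holomorphic in the unit disc with $E(0)=1$ and $|E|\le R$. The logarithms are formal, so $E$ is allowed to have zeros.

\begin{proposition}\label{P-count}
The series of type $(R,T,N)$ have at most
\[
\exp\big(C_RT^2\log N\,\log(NT)\big)
\]
distinct truncations modulo $z^N$, where $C_R$ depends only on $R$.
\end{proposition}

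\begin{proof}
Let $J<N$ be one of $1,2,4,\dots$, and put $J'=\min(2J,N)$. It is enough to show that a given truncation modulo $z^J$ extends in at most $\exp(C'_RT^2\log(NT))$ ways to the truncation modulo $z^{J'}$ of a series of type $(R,T,N)$.

\medskip
{\bf Step 1: the logarithmic derivative.} Put $r=e^{-1/J}$. To $G$ and $L$ as in \eqref{E-type} we attach the power series
\[
g(z)=\frac{rzL'(rz)}{JT}.
\]
For $k\le N$, the truncations of $G$ and $g$ modulo $z^k$ determine each other, and that of $g$ is real. If two series $G$ first differ in the coefficient of $z^k$, then so do their logarithms, and the difference is the same nonzero integer. So if $J\le k<J'$, the $k$th coefficients of the corresponding series $g$ differ by at least
\[
\frac{kr^k}{JT}\ge\delta:=\frac1{e^2T}.
\]

We have $g=p_0/q_0$, where $q_0(z)=E(rz)$ and
\[
p_0(z)=\frac1{JT}\Big(\theta rzE'(rz)+E(rz)\sum_{k\ge1}k\hat\sigma(k)r^kz^k\Big)
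\]
are holomorphic on the closed disc. On the unit circle $|E'(rz)|\le R/(1-r)\le2JR$. The sum over $k$ is the convolution of $\sigma$ with $rz/(1-rz)^2$, whose $L^1$ norm is $r/(1-r^2)\le J/2$. Hence $\|p_0\|_1\le3R$.

Let $h$ be the outer function with $h(0)>0$ and $|h|=1/\max(1,|p_0|)$ on the circle. By concavity of the logarithm, $h(0)\ge1/(1+\|p_0\|_1)\ge1/(4R)$. Multiplying $p_0$ and $q_0$ by $h/h(0)$, we find $(p,q)$ in the Hilbert space $H^2\oplus H^2$ with
\begin{equation}\label{E-pq}
p=gq,\qquad q(0)=1,\qquad\|(p,q)\|\le S:=6R^2.
\end{equation}

\medskip
{\bf Step 2: a tree of affine spaces.} Consider the series $g$ that have the given truncation modulo $z^J$. Their truncations modulo $z^k$, for $J\le k\le J'$, are the vertices of a rooted tree. To the vertex $g\bmod z^k$ we attach the closed affine space
\[
\{(p,q)\in H^2\oplus H^2\,:\,q(0)=1,\ p\equiv gq\pmod{z^k}\}
\]
and its element $x$ of least norm. By \eqref{E-pq}, the space is nonempty and $\|x\|\le S$. The space of a child lies in that of its parent. So if $x'$ belongs to a child of the vertex to which $x$ belongs, then
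\begin{equation}\label{E-pyth}
\|x'\|^2=\|x\|^2+\|x'-x\|^2.
\end{equation}

Let $x'=(p',q')$ and $x''=(p'',q'')$ belong to two children of $g\bmod z^k$, and let $\Delta$ be the difference between the $k$th coefficients of these children. Then $\Delta$ is the coefficient of $z^k$ in
\[
p'q''-p''q'=p'(q''-q')-q'(p''-p').
\]
Applying the Cauchy--Schwarz inequality to each side, we get
\[
\delta\le|\Delta|\le\min\big(S^2,\ S\|x''-x'\|\big).
\]
Thus a vertex has at most $1+S^2/\delta$ children, and at most one of them satisfies $\|x'-x\|<\delta/(2S)$.

Call a step from a vertex to a child {\it long} if $\|x'-x\|\ge\delta/(2S)$. By \eqref{E-pyth}, a path from the root has at most $4S^4/\delta^2$ long steps. A path to the last level is determined by the levels at which its long steps occur and the children chosen there. So there are at most
\[
\big(1+N(1+S^2/\delta)\big)^{4S^4/\delta^2}
\]
such paths, which is a bound of the required form.
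\end{proof}

\section{The main inequality}\label{S-main}

\begin{proposition}\label{P-main}
Let $f\in\Z[z]$ be monic, with a $\gamma$-majorant $\om$. Suppose that $m(f)=e^{-y}$ with $y\ge2$, and that $f$ has a root $\al$ with $\log|\al|\ge m(f)/\nu$, where $\nu\ge1$. Then
\[
y\ll\Omega^2\log^4(\nu y\Omega),\qquad\text{where }\Omega=\om(\nu^2y).
\]
\end{proposition}

\begin{proof}
Put
\[
\eps=m(f),\qquad P=1/\eps=e^y,\qquad N=\lceil50\nu^2y\rceil,\qquad T=C_1\om(N)\log N,
\]
where $C_1\ge1$ is a constant depending only on $\gamma$, to be fixed in Step 2. Note that $\om(N)\ll\Omega$ and $\log(NT)\ll\log(\nu y\Omega)$. The conclusion is therefore immediate if $y\ll\log(NT)$. So we may assume that
\begin{equation}\label{E-small}
N\le P^\eta\qquad\text{and}\qquad30NT\le P,
\end{equation}
with $\eta$ as in Proposition \ref{P-sieve}. Let $\mathcal R$ be the set of integers in $(P,2P]$ that have no prime factor $\le N$. Then $|\mathcal R|\gg P/\log N$.

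\medskip
{\bf Step 1: a family of integer series.} For $q\in\mathcal R$ define
\[
G_q=\prod_{k\ge1}(1-z^k)^{w_{qk}}\in1+z\Z[[z]].
\]
Let $1\le k<N$. Then $k$ is prime to $q$, and M\"obius inversion in \eqref{E-witt} gives
\[
\sum_{j\mid q}\frac{\mu(j)}j\ell_{qk/j}=-\frac1{qk}\sum_{q'\mid q}\sum_{k'\mid k}q'k'w_{q'k'}\sum_{j\mid q/q'}\mu(j)=-\frac1k\sum_{k'\mid k}k'w_{qk'}.
\]
The right side is the coefficient of $z^k$ in $\log G_q$. We apply Proposition \ref{P-decomp} with $D=N$ and $K=\lceil2PN\rceil$. By \eqref{E-b}, this coefficient equals
\begin{equation}\label{E-coeff}
b_{qk}+\hat\sigma(qk)+\rho_{qk}+\xi_{q,k},\qquad\text{where }\ \xi_{q,k}=\sum_{j\mid q,\ j>1}\frac{\mu(j)}j\ell_{qk/j}
\end{equation}
and $\|\sigma\|_1\ll\om(N)$.

\medskip
{\bf Step 2: at least half of the $G_q$ are of type $(e^2,T,N)$.} The products $qk$ with $q\in\mathcal R$ and $1\le k<N$ are distinct, since $k$ is the part of $qk$ composed of primes $\le N$. Hence
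\begin{equation}\label{E-rho}
\sum_{q\in\mathcal R}\sum_{k<N}|\rho_{qk}|^2\ll\frac{K\om(N)^2}N\ll P\om(N)^2.
\end{equation}

Every $j$ occurring in $\xi_{q,k}$ exceeds $N$. For fixed $j$, the integers $qk/j$ that occur are distinct and at most $2PN/j\le2P$. For $n\le2P$ every root satisfies $|\al|^n\le e^2$, so $|b_n|\le2e^2\eps$ by \eqref{E-sinh}. With Corollary \ref{C-mean}, this shows that $\sum_{n\le x}|\ell_n|\ll x\om(1)$ for $1\le x\le2P$. Therefore
\begin{equation}\label{E-xi}
\sum_{q\in\mathcal R}\sum_{k<N}|\xi_{q,k}|\ll\sum_{N<j\le2P}\frac1j\cdot\frac{PN}j\,\om(1)\ll P\om(1).
\end{equation}

By \eqref{E-rho}, \eqref{E-xi} and Markov's inequality, there is a subset $\mathcal R'\subseteq\mathcal R$ with $|\mathcal R'|\ge\frac12|\mathcal R|$ such that
\[
\Big(\sum_{k<N}|\rho_{qk}+\xi_{q,k}|^2\Big)^{1/2}\ll\om(N)\log N\qquad(q\in\mathcal R').
\]
For $q\in\mathcal R'$ put
\[
\sigma_q(t)=\frac1q\sum_{j=0}^{q-1}\sigma\Big(\frac{t+j}q\Big)+\sum_{k=1}^{N-1}(\rho_{qk}+\xi_{q,k})e^{2\pi ikt},
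\qquad
B_q(z)=\prod_{|\al|>1}\frac{1-\al^qz}{1-z/\bar\al^q}.
\]
The first term of $\sigma_q$ has Fourier coefficients $\hat\sigma(qk)$ and $L^1$ norm at most $\|\sigma\|_1$. The $L^1$ norm of the second is at most its $L^2$ norm. So we can fix $C_1$, in terms of $\gamma$ alone, such that $\|\sigma_q\|_1\le T$. Also $|B_q|\le e^{q\eps}\le e^2$ in the disc, and the coefficient of $z^k$ in $q^{-1}\log B_q$ is $b_{qk}$. Thus \eqref{E-coeff} says that
\begin{equation}\label{E-Gq}
\log G_q\equiv\frac1q\log B_q+\sum_{k\ge1}\hat\sigma_q(k)z^k\pmod{z^N},
\end{equation}
and $G_q$ is of type $(e^2,T,N)$.

\medskip
{\bf Step 3: these series are distinct modulo $z^N$.} Suppose that $q\ne q'$ lie in $\mathcal R'$ and that $G_q\equiv G_{q'}\pmod{z^N}$. By \eqref{E-Gq},
\begin{equation}\label{E-close}
|b_{qk}-b_{q'k}|\le2T\qquad(1\le k<N).
\end{equation}
Let $\la$ be the largest value of $\log|\al|$, so that $P\la\ge1/\nu$. Let $\mathcal A$ be the multiset of roots with $\log|\al|\ge\la/4$. It has at most $4\eps/\la\le4\nu$ elements. We estimate the contribution of the other roots to $b_{qk}$ by \eqref{E-sinh}. Using $q\le2P$ and \eqref{E-small}, we find for $k<N$ that
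\[
\Big|kb_{qk}+\frac1q\sum_{\al\in\mathcal A}\al^{qk}\Big|\le\frac{4\nu}q+2k\eps\,e^{kP\la/2}\le2e^{kP\la/2}.
\]
The same holds for $q'$. Hence, by \eqref{E-close} and \eqref{E-small}, the sums
\[
\Sigma_k=\frac1q\sum_{\al\in\mathcal A}(\al^q)^k-\frac1{q'}\sum_{\al\in\mathcal A}(\al^{q'})^k
\]
satisfy
\begin{equation}\label{E-upper}
|\Sigma_k|\le2NT+4e^{kP\la/2}\le Pe^{kP\la/2}\qquad(1\le k<N).
\end{equation}

Now $\Sigma_k$ is a power sum with at most $8\nu$ terms, and its largest base has modulus at least $e^{P\la}$. However the terms are ordered, a nonempty partial sum of their coefficients has the form $i/q-i'/q'$, where $0\le i,i'\le4\nu$ and $(i,i')\ne(0,0)$. This cannot vanish. Indeed, if $iq'=i'q$, then $i$ and $i'$ are both positive and less than $N$, so they are prime to $qq'$; then $q\mid q'$ and $q'\mid q$. Each partial sum therefore has modulus at least $1/(4P^2)$.

Apply Proposition \ref{P-Turan} with $h=\lceil N/2\rceil$, noting that $h+8\nu<N$. It gives an integer $k$ with $N/2<k<N$ and
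\[
|\Sigma_k|\ge(8eN)^{-8\nu}(4P^2)^{-1}e^{kP\la}\ge P^{-11\nu}e^{kP\la}.
\]
Comparing this with \eqref{E-upper}, we get
\[
\frac N{4\nu}\le\frac{kP\la}2\le12\nu\log P=12\nu y.
\]
So $N\le48\nu^2y$, contrary to the choice of $N$.

\medskip
{\bf Step 4: conclusion.} By Steps 2 and 3 and Proposition \ref{P-count},
\[
\log|\mathcal R'|\ll T^2\log N\,\log(NT).
\]
Since $|\mathcal R'|\gg e^y/\log N$, it follows that
\[
y\ll\om(N)^2\log^3N\,\log(NT)\ll\Omega^2\log^4(\nu y\Omega).\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{T-1} and \ref{T-2}}\label{S-proof12}

\begin{proof}
Suppose that $m(f)>0$, and write $m(f)=e^{-y}$. Both theorems are trivial if $y<2$, so let $y\ge2$. Then $m(f)<\log2$, so $a_0=\pm1$, and we may take $f$ to be monic. Now $m(f)$ is a sum of at most $\nu$ terms $\log|\al|$, one of which is at least $m(f)/\nu$. Hence Proposition \ref{P-main} applies, with the majorants of Lemma \ref{L-majorant}.

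For Theorem \ref{T-1} put $X=3A\nu$. Here $\gamma=1/4$ and $\Omega\ll\log(Xy)$, so
\[
y\ll\log^6(Xy)\ll\log^6X+\log^6y.
\]
Thus $y\ll\log^6X$, with an absolute implied constant.

For Theorem \ref{T-2} put $X=2\nu\log3A>2$. Here $\Omega=\log A+C_\beta(\nu^2y)^\gamma\ll Xy^\gamma$, so
\[
y\ll X^2y^{2\gamma}\log^4(Xy)\ll X^3y^{\gamma+1/2}.
\]
As $\gamma<1/2$, this gives $y\le X^{C(\beta)}$.
\end{proof}

\section{Proof of Theorem \ref{T-3}}\label{S-proof3}

\begin{proof}
With $\phi$ as in \eqref{E-split}, define real numbers $t_j$ by $-nc_n=\sum_{j\mid n}jt_j$. Since $|nc_n|\le d$, M\"obius inversion shows that $|jt_j|$ is at most $d$ times the number of divisors of $j$. So there is an integer $n_0$, depending on $f$, such that $|t_j|\le j^{-1/2}$ for $j>n_0$. Moreover,
\[
\phi(z)=\sum_{j\ge1}t_j\log(1-z^j)\qquad(|z|<1).
\]
Let $\kappa(v)=-\log(1-e^{-v})$. This function is decreasing, and both $\kappa(v)^2$ and $v^{-1/2}\kappa(v)$ are integrable on $(0,\infty)$. For $x\ge1$ and $|z|\le e^{-1/x}$ we have $\big|\log|1-z^j|\big|\le\kappa(j/x)$, and comparison with integrals gives
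\begin{equation}\label{E-kappa}
\sum_{j\ge1}\kappa(j/x)^2\ll x,\qquad\sum_{j>n_0}|t_j|\,\kappa(j/x)\ll\sqrt x.
\end{equation}
All implied constants in this proof are absolute.

For $j\le n_0$ choose independent random integers $k_j\in\{\lfloor t_j\rfloor,\lceil t_j\rceil\}$ with mean $t_j$, and consider the harmonic function
\[
\psi(z)=\sum_{j\le n_0}(t_j-k_j)\log|1-z^j|.
\]
By Hoeffding's inequality \cite{Ho} and \eqref{E-kappa}, there is an absolute constant $C_2$ such that, at a given point of the circle $|z|=e^{-1/x}$, the inequality $\psi(z)\le C_2\sqrt{x\log2x}$ fails with probability at most $(2x)^{-5}$. For each $x=1,2,4,\dots$ take $x^2$ equally spaced points on that circle. The sum of $x^2(2x)^{-5}$ over these $x$ is less than $1$, so we can fix the $k_j$ so that the inequality holds at all these points.

On the same circle, the derivative of $\psi$ with respect to $\arg z$ has modulus at most $\sum_jj/(e^{j/x}-1)\ll x^2$. So $\psi\le C_2\sqrt{x\log2x}+O(1)$ on the whole circle. By the maximum principle, there is an absolute constant $C_3$ such that
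\begin{equation}\label{E-psi}
\psi(z)\le C_3\sqrt{x\log2x}\qquad\text{for all real }x\ge1\text{ and }|z|\le e^{-1/x}.
\end{equation}

Let $s=\sum_{j\le n_0}|k_j|$, and let $Q\ge s^2$ be a positive multiple of $n_0!$. Then
\[
\Psi(z)=(1-z^Q)^s\prod_{j\le n_0}(1-z^j)^{-k_j}
\]
is, up to sign, a product of cyclotomic polynomials, and $\Psi(0)=1$. For $|z|\le e^{-1/x}$ we have
\[
s\log|1-z^Q|\le se^{-Q/x}\le s\sqrt{x/Q}\le\sqrt x.
\]
Together with \eqref{E-split}, \eqref{E-kappa} and \eqref{E-psi}, this gives
\[
\log|F(z)\Psi(z)|\le m(f)+O\big(\sqrt{x\log2x}\,\big)\qquad(|z|\le e^{-1/x}).
\]
Cauchy's inequality with $x=n^{2/3}$ now gives the stated bound for the coefficient of $z^n$ in $F\Psi$. This coefficient is $a_n'$ for the monic polynomial $f(z)\,z^{\deg\Psi}\Psi(1/z)$.
\end{proof}

\section{Proof of Theorem \ref{T-4}}\label{S-proof4}

\begin{proof}
In this proof constants may depend on $A$ and $\beta$. Let $\tau\in\mathcal T(A,\beta)$, and let $f$ be a Salem polynomial for $\tau$ satisfying \eqref{E-growth}. By Theorem \ref{T-2} we have $\tau\ge\tau_0$ for some constant $\tau_0>1$. Since $|a_n|\le Ae^n$, the polynomial $F$ has no zero with $|z|<1/R$, where $R=e(A+1)$. So $\mathcal T(A,\beta)\subseteq[\tau_0,R]$.

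Let $N\ge2$ and $\gamma=\beta/(1-\beta)$. By Lemma \ref{L-majorant} and Proposition \ref{P-decomp} with $D=K=N$, we have $c_n=\hat\sigma(n)$ for $1\le n\le N$, where $\|\sigma\|_1\le T$ for some $T$ with $1\le T\ll N^\gamma$ that does not depend on $f$. By \eqref{E-split}, $F$ is of type $(R,T,N+1)$. Proposition \ref{P-count} then leaves only $\exp(O(N^{2\gamma}\log^2N))$ possible values for $\ell_N$.

By \eqref{E-b} we have $|\tau^N+N\ell_N|\le NT+1$. So the numbers $\tau$ giving a fixed value of $\ell_N$ lie in an interval of length $O(T\tau_0^{-N})$. As $2\gamma<1$, we have covered $\mathcal T(A,\beta)$, and hence its closure, by $e^{o(N)}$ closed intervals of length $O(\tau_0^{-N/2})$. This holds for every $N$, so the upper box dimension is zero.
\end{proof}

\section{Questions and conjectures}\label{S-Q}

\begin{enumerate}
\item[1.] Can the dependence on $\nu$ be removed from Theorem \ref{T-1}? This would settle Lehmer's problem for all polynomials of bounded height. In our proof $\nu$ controls the number $N$ of coefficients needed to tell the series $G_q$ apart.

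\item[2.] How can one pass the exponent $1/3$? The proof of Theorem \ref{T-2} applies unchanged when $F$ is any series in $1+z\Z[[z]]$ that satisfies \eqref{E-growth} for all $n$ and has at most $\nu$ zeros in the disc. For such series the statement is false when $\beta>1/3$. Indeed, for any real $\tau\in(1,2)$ write $1-\tau z=\prod_j(1-z^j)^{t_j}$, and round all the $t_j$ at random as in Section \ref{S-proof3}. With positive probability this gives an integer series whose only zero in the disc is $1/\tau$, and whose $n$th coefficient is at most $\exp(O(n^{1/3}\sqrt{\log2n}))$ in modulus. So a proof for $\beta>1/3$ must use the fact that $F$ is a polynomial.
\end{enumerate}

Finally, Boyd \cite{Bo77} has suggested that the Pisot and Salem numbers together form a closed set. Theorem \ref{T-4} supports the following statement in that direction, which would be an analogue for bounded height of the closedness theorem of \cite{Sm} for bounded length.

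\begin{conj}
If $A\ge1$ and $0<\beta<1/3$, then every limit point of $\mathcal T(A,\beta)$ is a Pisot number.
\end{conj}

\begin{thebibliography}{99}

\bibitem{BDM} P. Borwein, E. Dobrowolski and M. J. Mossinghoff, Lehmer's problem for polynomials with odd coefficients, Ann. of Math. (2) {\bf 166} (2007), 347--366.

\bibitem{Bo77} D. W. Boyd, Small Salem numbers, Duke Math. J. {\bf 44} (1977), 315--328.

\bibitem{BoSpec} D. W. Boyd, Speculations concerning the range of Mahler's measure, Canad. Math. Bull. {\bf 24} (1981), 453--469.

\bibitem{Di} V. Dimitrov, A proof of the Schinzel--Zassenhaus conjecture on polynomials, arXiv:1912.12545.

\bibitem{Do79} E. Dobrowolski, On a question of Lehmer and the number of irreducible factors of a polynomial, Acta Arith. {\bf 34} (1979), 391--401.

\bibitem{Do06} E. Dobrowolski, Mahler's measure of a polynomial in terms of the number of its monomials, Acta Arith. {\bf 123} (2006), 201--231.

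\bibitem{DLS} E. Dobrowolski, W. Lawton and A. Schinzel, On a problem of Lehmer, in: Studies in Pure Mathematics, Birkh\"auser, Basel, 1983, 135--144.

\bibitem{DS} E. Dobrowolski and C. Smyth, Mahler measures of polynomials that are sums of a bounded number of monomials, arXiv:1606.04376.

\bibitem{DP} J. Dufresnoy and Ch. Pisot, \'Etude de certaines fonctions m\'eromorphes born\'ees sur le cercle unit\'e. Application \`a un ensemble ferm\'e d'entiers alg\'ebriques, Ann. Sci. \'Ecole Norm. Sup. (3) {\bf 72} (1955), 69--92.

\bibitem{HR} H. Halberstam and H.-E. Richert, Sieve Methods, Academic Press, London, 1974.

\bibitem{Ho} W. Hoeffding, Probability inequalities for sums of bounded random variables, J. Amer. Statist. Assoc. {\bf 58} (1963), 13--30.

\bibitem{Ko} B. Korenblum, An extension of the Nevanlinna theory, Acta Math. {\bf 135} (1975), 187--219.

\bibitem{Le} D. H. Lehmer, Factorization of certain cyclotomic functions, Ann. of Math. (2) {\bf 34} (1933), 461--479.

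\bibitem{MS} J. McKee and C. Smyth, Short Salem polynomials, arXiv:2605.19013.

\bibitem{Mi} M. Mignotte, Entiers alg\'ebriques dont les conjugu\'es sont proches du cercle unit\'e, S\'em. Delange--Pisot--Poitou {\bf 19} (1977/78).

\bibitem{Mo} H. L. Montgomery, Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis, CBMS Regional Conf. Ser. in Math. {\bf 84}, Amer. Math. Soc., 1994.

\bibitem{Ng} K. D. Nguyen, Algebraic numbers and Fourier analysis: Salem's third problem, arXiv:2604.18875.

\bibitem{No} A. B. J. Novikoff, On convergence proofs on perceptrons, in: Proc. Sympos. Math. Theory of Automata (New York, 1962), 615--622.

\bibitem{Pa} M. Pathiaux, Sur les multiples de polyn\^omes irr\'eductibles associ\'es \`a certains nombres alg\'ebriques, S\'em. Delange--Pisot--Poitou {\bf 14} (1972/73).

\bibitem{Sa} R. Salem, Algebraic Numbers and Fourier Analysis, Heath, Boston, 1963.

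\bibitem{Sm71} C. J. Smyth, On the product of the conjugates outside the unit circle of an algebraic integer, Bull. London Math. Soc. {\bf 3} (1971), 169--175.

\bibitem{Sm} C. Smyth, Closed sets of Mahler measures, arXiv:1606.04338.

\end{thebibliography}

\end{document}
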